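\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\def\cH{\mathcal H}
\def\cC{\mathcal C}
\def\cA{\mathcal A}
\def\Gm{\Gamma}
\def\Aut{\mathsf{Aut}}
\def\NCSP{\#\mathsf{CSP}}
\def\NpCSP{\#_p\mathsf{CSP}}
\def\id{\mathrm{id}}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\br{\mathbf r}\def\bs{\mathbf s}
\def\bu{\mathbf u}\def\bv{\mathbf v}\def\bw{\mathbf w}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}
\def\bo{\mathbf 0}
\def\tp#1{^{\otimes #1}}

\title{Modular Counting CSP: A Dichotomy for Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complexity of counting the solutions of a Constraint Satisfaction Problem modulo a prime $p$ is known for graphs and for two-element structures. We prove a dichotomy for all primes and all finite relational structures: the problem is either $\#_p$P-complete, or solvable in polynomial time with an oracle from the polynomial hierarchy. The two cases are disjoint unless the hierarchy collapses, and they are separated by the existence of one kind of gadget. The same holds for constraints with weights in an arbitrary finite field, and so for partition functions over such fields.

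The proof is based on a new notion of rigidity. If a structure has what we call a controlled symmetry, its counting problem reduces to weighted problems over smaller domains. If it has none, the automorphisms of its powers are determined by polynomially many points, and primitive positive definitions can be simulated modulo $p$. Whether the oracle can be removed remains open.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Exact counting of the solutions of a Constraint Satisfaction Problem (CSP) is classified for every finite constraint language \cite{Bul13,DR13}, even with complex weights \cite{CC17}. Counting modulo a prime has resisted such a classification. Solutions may cancel, so that hard problems become easy, and the cancellation also destroys the gadgets on which the hardness proofs for exact counting depend.

\medskip\noindent
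\textbf{Modular counting CSP.}
Let $\cH$ be a finite relational structure and $p$ a prime. The problem $\NpCSP(\cH)$ asks for the number of homomorphisms from a given structure to $\cH$, modulo $p$. It belongs to Faben's class $\#_p$P \cite{Fab08}, and completeness is understood with respect to Turing reductions.

If $\cH$ has an automorphism of order $p$, then restricting $\cH$ to its fixed points does not change any count modulo $p$. Repeating this step gives a structure $\cH^{*p}$ with no such automorphism \cite{FJ15,BK22}. Over $\cH^{*p}$ one may use constants in instances without changing the complexity.

\medskip\noindent
\textbf{Earlier results.}
Two-element structures were classified by Faben \cite{Fab08}, and with weights by Guo, Huang, Lu and Xia \cite{GHLX11}. For graphs, Faben and Jerrum \cite{FJ15} conjectured that $\NpCSP(\cH)$ is hard whenever exact counting over $\cH^{*p}$ is hard. Bulatov and Kazeminia \cite{BK22} proved this conjecture.

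Kazeminia and Bulatov \cite{KB25} began the study of general structures and identified three obstacles. The absence of automorphisms of order $p$ is too weak a form of rigidity. The automorphisms of the powers $\cH^k$ lack the product structure they have for graphs. Primitive positive (pp-) definitions are therefore not known to give reductions. In \cite{BK25} the same authors obtained partial classifications for three-element and conservative structures. They also pointed out that for odd $p$ one has to understand partition functions over finite fields, a problem they describe as wide open.

\medskip\noindent
\textbf{Our results.}
A structure \emph{simulates independent sets} if there are three fixed gadgets over it, which may use constants, with the following property. If they are placed on the left vertices, the right vertices and the edges of any bipartite graph, the resulting count equals the number of independent sets of the graph modulo $p$. The formal definition is in Section~\ref{sec:gadgets}.

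\begin{theorem}\label{the:main}
Let $p$ be a prime and $\cH$ a finite relational structure. If $\cH^{*p}$ simulates independent sets, then $\NpCSP(\cH)$ is $\#_p\mathrm P$-complete. Otherwise it belongs to $\mathrm{FP}^{\Sigma_j^{\mathrm P}}$ for some $j$.
\end{theorem}

Toda and Ogiwara \cite{TO92} proved that $\mathrm{PH}\subseteq\mathrm{BP}\cdot\mathrm{Mod}_p\mathrm P$. Hence a problem falling under both cases would collapse the polynomial hierarchy. If the hierarchy is infinite, Theorem~\ref{the:main} determines exactly which problems $\NpCSP(\cH)$ are $\#_p$P-complete. Meng, Wang and Xia \cite{MWX25} proved a dichotomy with an oracle on the easy side for Eulerian orientations.

Our induction introduces weights, so we prove the following more general statement. For a finite set $\Gm$ of functions on a finite domain with values in a field, $\NCSP(\Gm)$ is the problem of summing, over all assignments, a given product of functions from $\Gm$. The language $\Gm^{*p}$ is obtained in the same way as $\cH^{*p}$.

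\begin{theorem}\label{the:weighted}
Let $K$ be a finite field of characteristic $p$, and $\Gm$ a finite set of $K$-valued functions on a finite domain. If $\Gm^{*p}$ simulates independent sets, then $\NCSP(\Gm)$ is $\#_p\mathrm P$-hard. Otherwise it belongs to $\mathrm{FP}^{\Sigma_j^{\mathrm P}}$ for some $j$.
\end{theorem}

Theorem~\ref{the:main} is the case of $0/1$-valued functions and $K=\mathbb F_p$. A single binary function gives the partition function of an arbitrary matrix over $K$, evaluated on directed multigraphs with loops allowed.

The proof addresses the three obstacles above. In Section~\ref{sec:overview} we define \emph{controlled symmetries}, and call a structure \emph{strongly rigid} if it has only trivial ones. A nontrivial controlled symmetry reduces the problem to smaller domains. In its absence we have the following.

\begin{theorem}\label{the:structure}
Let $\cH$ be strongly rigid, with at least two elements, one of which is denoted $0$.
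\begin{enumerate}
\item[(1)] There is $c$ such that, for every $N$, an automorphism of $\cH^N$ fixing the constant tuples is determined by its values on the tuples with at most $c$ entries different from $0$.
\item[(2)] For every prime $p$, every relation pp-definable in $\cH$ with constants is the set of tuples on which some gadget over $\cH$ has a nonzero count modulo $p$.
\end{enumerate}
\end{theorem}

\medskip\noindent
\textbf{What remains open.}
We do not prove that the easy problems are in FP, and our $j$ depends on the structure. We also do not give a procedure deciding the criterion.

The oracle cannot simply be replaced by an algorithm for the decision CSP. Consider $\mathbb Z_p\times\{0,1\}$ with one ternary relation, requiring that the first components sum to $0$ and that exactly one second component be $1$. Its decision problem is NP-complete. Yet the count vanishes modulo $p$ unless the homogeneous linear system has only the zero solution, and in that case Gaussian elimination finds the only candidate for the second components.

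%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

Throughout, $K$ is a field of characteristic $p$ with $q$ elements, and $[n]=\{1,\dots,n\}$. The \emph{support} of a function is the set where it is nonzero. A \emph{row} of a function is obtained by fixing the value of a designated variable, or of a designated tuple of variables. Two nonzero vectors are \emph{proportional} if one is a multiple of the other. Two nonzero tensor products of vectors are proportional if and only if their corresponding factors are.

\subsection{Languages and gadgets}\label{sec:gadgets}

A \emph{language} $\Gm$ consists of finitely many finite nonempty sets, called \emph{sorts}, and a possibly infinite set of functions $f:D_1\times\dots\times D_n\to K$, where $n\ge0$ and the $D_i$ are sorts. A \emph{constraint} is an expression $f(t_1,\dots,t_n)$ in which each $t_i$ is a variable or a constant of sort $D_i$.

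A \emph{gadget} consists of a scalar from $K$, finitely many variables, each declared \emph{free} or \emph{hidden}, and a finite list of constraints on them. It defines a function of the free variables: the scalar times the sum, over the hidden variables, of the product of the constraints. An \emph{instance} is a gadget without free variables, and the element of $K$ it defines is its \emph{value}.

The \emph{degree} of a variable is the number of its occurrences in the constraints. The numbers $1,q,2q-1,\dots$ are called \emph{regular}; they satisfy $\lambda^\delta=\lambda$ for all $\lambda\in K$. A gadget is \emph{regular} if all its variables have regular degrees. A language is \emph{closed} if it contains the function defined by each regular gadget over it. In a closed language we can substitute constants and sum out variables. The set of all functions defined by gadgets over a given language is closed. We need the restriction on degrees because the reduction in Section~\ref{sec:reduction} respects only regular gadgets.

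A language \emph{simulates independent sets} if there are gadgets $P(\bx)$, $Q(\by)$, $E(\bx,\by)$ over it such that, for every bipartite graph with parts $L,R$, the instance
\[
\prod_{l\in L}P(\bx_l)\prod_{r\in R}Q(\by_r)\prod_{lr\text{ an edge}}E(\bx_l,\by_r)
\]
has as its value the number of independent sets of the graph, taken in $K$. Each copy of a gadget has its own hidden variables. The simulation is \emph{regular} if all these instances are regular. Counting independent sets in bipartite graphs modulo $p$ is $\#_p$P-complete \cite{Fab08}.

\subsection{Adding constants}

The following observation underlies our versions of Lov\'asz's counting argument \cite{Lov67}.

\begin{lemma}\label{lem:indicator}
Let $\mathcal F$ be a set of functions from a finite set $S$ to a field, and let $s\in S$. The indicator of $\{s'\mid f(s')=f(s)\text{ for all }f\in\mathcal F\}$ is a linear combination of products, possibly empty, of members of $\mathcal F$.
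\end{lemma}

\begin{proof}
For each $s'$ outside this set choose $f$ with $f(s')\ne f(s)$. Multiply the functions $(f-f(s'))/(f(s)-f(s'))$.
\end{proof}

Instances of $\NCSP(\Gm)$ contain no constants. The next lemma is known for relational structures \cite{BK22,KB25}.

\begin{lemma}\label{lem:constants}
Let $\Gm$ be a finite language with one sort. Then $\NCSP(\Gm)$ is Turing equivalent to evaluating instances with constants over $\Gm^{*p}$.
\end{lemma}

\begin{proof}
An automorphism of order $p$ permutes the assignments of an instance without constants and preserves their weights. So only the assignments into its fixed points contribute. We may therefore assume that $\Gm=\Gm^{*p}$, and that its domain $D$ is nonempty. The order of its automorphism group $G$ is then prime to $p$.

Given an instance with value $Z$, introduce a variable $v_a$ for each $a\in D$ and replace the constant $a$ by $v_a$. Apply Lemma~\ref{lem:indicator} to all constraints and all equalities on the variables $v_a$, at the assignment $v_a=a$. This expresses the indicator of $G$ as a fixed linear combination of products. An equality is implemented by identifying two variables. Hence $|G|\cdot Z$ is a fixed linear combination of values of instances without constants.
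\end{proof}

\subsection{Powers and their automorphisms}

Let $\Gm$ have a single sort $D$. For an $n$-ary function $f$ and $\bz_1,\dots,\bz_n\in D^k$ put
\[
f\tp k(\bz_1,\dots,\bz_n)=\prod_{i\in[k]}f(\bz_1[i],\dots,\bz_n[i]).
\]
Let $\Aut_k$ be the group of permutations of $D^k$ that fix every constant tuple and preserve $f\tp k$ for all $f\in\Gm$. These permutations also preserve $F\tp k$ for every function $F$ defined by a gadget. The group $\Aut_k$ contains the coordinate permutations $S_k$, and $\Aut_k\times\Aut_l\subseteq\Aut_{k+l}$.

The \emph{components} of $\Phi\in\Aut_k$ are its coordinate functions $\Phi_1,\dots,\Phi_k:D^k\to D$. Let $\cC$ be the set of all operations obtained from components by permuting, identifying and adding variables. A composition of components on disjoint sets of variables is a component. Hence $\cC$ is a clone: it contains the projections $\pi_i$ and is closed under composition. Its operations are idempotent, that is, $g(a,\dots,a)=a$. Acting coordinatewise, they preserve the support of every $f\in\Gm$.

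A relation preserved by $\cC$ is called \emph{invariant}. A \emph{congruence} of an invariant relation is an equivalence relation on it that is preserved by $\cC$.

\subsection{Summation with oracles}

The functions arising in our induction have unbounded arity and no explicit description. Such a function $f$ is given by the list of its sorts and an oracle for its values. A quantity is \emph{PH-computable from $f$} if a polynomial time machine computes it with an oracle from a fixed level of the polynomial hierarchy relative to $f$. The machines involved must not depend on $f$. If $g$ is PH-computable from $f$, possibly with extra parameters, then everything PH-computable from $g$ is PH-computable from $f$; the levels add up.

A language is \emph{summable} if $\sum_\bx f(\bx)$ is PH-computable from $f$, for $f$ in the language.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
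\section{Overview of the Results}\label{sec:overview}

The statement we prove by induction is the following.

\begin{theorem}\label{the:closed}
Every closed language without a regular simulation of independent sets is summable.
\end{theorem}

\noindent
\textbf{Controlled symmetries.}
Let $\Gm$ have a single sort $D$ with $|D|\ge2$, and let $m\ge1$. A \emph{controlled symmetry} of $\Gm$ on $D^m$ is a family of permutations $\theta_h$ of $D^m$, one for each mapping $h:D\to D$, with two properties.
\begin{itemize}
\item[(C1)] If $h$ is constant, then $\theta_h$ is the identity.
\item[(C2)] If $f\in\Gm$ and $f(h_1(b),\dots,h_n(b))\ne0$ for all $b\in D$, then
\[
f\tp m(\theta_{h_1}\bz_1,\dots,\theta_{h_n}\bz_n)=f\tp m(\bz_1,\dots,\bz_n)\qquad\text{for all }\bz_1,\dots,\bz_n\in D^m.
\]
\end{itemize}
Thus a family of solutions indexed by $D$ determines a symmetry, and this symmetry acts trivially at every variable on which the solutions agree. The controlled symmetry is \emph{nontrivial} if $\theta_\id$ is not the identity. The language is \emph{strongly rigid} if there is no nontrivial one for any $m$. A relational structure is treated as a language of $0/1$-valued functions, and for it the notion does not depend on $K$.

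If (C2) holds for $\Gm$, it holds for every function defined by a gadget. Indeed, for each $b$ choose values of the hidden variables that make all constraints nonzero. This assigns a mapping $h$ to each hidden variable, and constants receive constant mappings. Property (C2) always holds for the equality relation.

\begin{example}\rm
Linear equations over $\mathbb Z_p$ have the controlled symmetry $\theta_h(x)=x+h(1)-h(0)$. The structure $\mathcal T_p$ of \cite{KB25} has $p$ elements that only the constants distinguish; let $\theta_h$ rotate them whenever $h$ is not constant. For a language of equality and unary weights, take $m=2$ and let $\theta_h$ exchange the two coordinates whenever $h$ is not constant.
\end{example}

The closest earlier notion is that of a $p$-automorphic polynomial \cite{BK25}. We allow several copies of the domain and permutations of any order. The last example is a version of the Fredkin gate. The groups $\Aut_k$ form a class of reversible gates of the kind studied in \cite{AGS17,Jer18}, and this point of view guided Section~\ref{sec:powers}.

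\medskip\noindent
\textbf{The reduction.}
Suppose there is a nontrivial controlled symmetry. In Section~\ref{sec:reduction} we find a set $W$ of variables such that fixing $W$ confines every other variable to a proper subset of $D$. After those other variables are summed out, every variable of $W$ has two values that can be merged. Both steps lead to smaller sorts.

\medskip\noindent
\textbf{The strongly rigid case.}
In Section~\ref{sec:powers} we bound the size of $\Aut_N$ and deduce that the algebra $(D,\cC)$ is nilpotent. In Section~\ref{sec:pp} we use this to construct weights that prevent cancellation on all classes of a congruence at once. In Section~\ref{sec:hardness} these weights let us follow the pattern of exact counting: a nonrectangular relation gives hardness, and otherwise a Mal'tsev operation gives an algorithm.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
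\section{Reduction to Smaller Domains}\label{sec:reduction}

In Sections~\ref{sec:reduction}--\ref{sec:hardness}, $\Gm$ is a closed language with a single sort $D$, and $d=|D|\ge2$. We derive from it two languages with smaller sorts.

The sorts of $\Gm'$ are the nonempty proper subsets of $D$. Whenever $f\in\Gm$ vanishes outside a product of such subsets, $\Gm'$ contains the restriction of $f$ to that product.

The language $\Gm''$ merges proportional rows, as is done in the study of partition functions \cite{CCL13}. A \emph{type} is a triple $\kappa=(a,a',\lambda)$ with $a\ne a'$ in $D$ and $\lambda\in K$. A variable of $f$ \emph{has type} $\kappa$ if its row at $a'$ is $\lambda$ times its row at $a$. For each type, $\Gm''$ has a separate sort $D_\kappa$, a copy of $D\setminus\{a'\}$. Put $\omega_\kappa(a)=1+\lambda$ and $\omega_\kappa(b)=1$ for $b\ne a$. If the variables of $f\in\Gm$ have types $\kappa_1,\dots,\kappa_n$, then $\Gm''$ contains the function
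\[
f''(x_1,\dots,x_n)=f(x_1,\dots,x_n)\prod_i\omega_{\kappa_i}(x_i)\qquad\text{on }D_{\kappa_1}\times\dots\times D_{\kappa_n}.
\]
Passing from $f$ to $f''$ commutes with summing out a variable. In particular $f$ and $f''$ have the same sum.

\begin{lemma}\label{lem:derived}
The languages $\Gm'$ and $\Gm''$ are closed. If one of them has a regular simulation of independent sets, so does $\Gm$.
\end{lemma}

\begin{proof}
Take a regular gadget over $\Gm'$ and replace each function by the member of $\Gm$ it came from. Every variable occurs in a constraint, so the product of the constraints vanishes when a variable leaves its sort. The new gadget therefore defines the old function extended by zeros.

Do the same for a regular gadget over $\Gm''$, moving the factors $\omega_\kappa$ at constant arguments into the scalar. Let $\Pi$ be the product of the new scalar and constraints. A variable of sort $D_\kappa$ has regular degree $\delta$, so $\lambda^\delta=\lambda$ and $\omega_\kappa^\delta=\omega_\kappa$. Hence it has type $\kappa$ in $\Pi$, and the corresponding product for the old gadget is $\Pi''$. If the new gadget defines $F\in\Gm$, the old one defines $F''$.

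In both cases the replacement is made constraint by constraint and preserves the values of regular instances. So it carries a regular simulation to a regular simulation.
\end{proof}

\begin{proposition}\label{pro:reduction}
If $\Gm$ is not strongly rigid and $\Gm',\Gm''$ are summable, then $\Gm$ is summable.
\end{proposition}

\begin{proof}
Let $f\in\Gm$ be $n$-ary, with support $\Omega$. Start with $W=\emptyset$ and consider $v=1,\dots,n$ in turn. Add $v$ to $W$ if there are tuples $\bs_b\in\Omega$, $b\in D$, that agree on the current $W$ and satisfy $\bs_b[v]=b$. This is an NP query relative to $f$.

Let $F\in\Gm$ be obtained from $f$ by summing out the variables outside the final set $W$. Fix an assignment $\by$ to $W$. By construction, the tuples of $\Omega$ extending $\by$ take only a proper subset of $D$ at each variable outside $W$. We find these subsets by NP queries. Then $F(\by)$ is either zero or the sum of a function from $\Gm'$. So $F$ is PH-computable from $f$.

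We claim that every variable of $F$ has a type. Fix $m$ such that there is a nontrivial controlled symmetry on $D^m$. Let $\Theta$ be the set of permutations $\theta_\id$, over all controlled symmetries $\theta$ on $D^m$. Controlled symmetries can be composed, so $\Theta$ is a nontrivial group. It contains every $\theta_h$, because $h'\mapsto\theta_{h'\circ h}$ is again a controlled symmetry.

Let $G$ be the group of tuples in $\Theta^n$ that preserve $f\tp m$. Take $v\in W$ and the tuples $\bs_b$ that caused $v$ to be added. Apply (C2) to the mappings $h_u(b)=\bs_b[u]$. For each $\vartheta\in\Theta$ we obtain an element of $G$ that equals $\vartheta$ at $v$ and is the identity at the earlier members of $W$. We can make it the identity at the later members as well. This follows by downward induction on $v$, multiplying by the elements already constructed for the later members.

Now sum out the variables outside $W$. It follows that $F\tp m$ is preserved when $\vartheta$ is applied at $v$ alone. Choose $\vartheta$ and $\bz$ with $\bz'=\vartheta\bz\ne\bz$. The rows $F_b$ of $F$ at $v$ satisfy
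\[
F_{\bz[1]}\otimes\dots\otimes F_{\bz[m]}=F_{\bz'[1]}\otimes\dots\otimes F_{\bz'[m]}.
\]
So either some row is zero, or the rows at two distinct elements are proportional. In both cases $v$ has a type.

Types can be found by coNP queries relative to $F$. Hence $F''\in\Gm''$ is PH-computable from $f$, and so is its sum, which equals the sum of $f$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Automorphisms of Powers}\label{sec:powers}

\subsection{Finding a symmetric automorphism}

We use two classical facts.

The first concerns the symmetric group \cite[\S4, \S11]{Jam78}. Every simple $\mathbb F_\ell S_N$-module is a quotient $S^\mu/(S^\mu\cap S^{\mu\perp})$ of a Specht module. For a tableau $\tau$ of shape $\mu$, the module $S^\mu$ is generated by the polytabloid $e_\tau=\kappa_\tau\{\tau\}$, where $\kappa_\tau$ is the product of the antisymmetrizers of the columns. Moreover $\kappa_\tau u=\langle u,e_\tau\rangle e_\tau$ for all $u\in S^\mu$.

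The second is Schreier's conjecture: the outer automorphism group of a finite simple group is solvable. It is a consequence of the classification of finite simple groups; see \cite{DM96}.

\begin{lemma}\label{lem:symmetric}
Let $M\ne1$ be a group of permutations of $D^N$ normalized by $S_N$. There are $g\in M\setminus\{1\}$ and a partition of $[N]$ into at most $4d^3+3$ \emph{families} with the following property. Each family is divided into ordered \emph{blocks} of a common size at most $d^2$, and $g$ commutes with every even permutation of the blocks of any one family.
\end{lemma}

\begin{proof}
Let $V$ be a minimal nontrivial subgroup of $M$ normalized by $S_N$. It has no proper nontrivial characteristic subgroup. So it is elementary abelian or a direct product of nonabelian simple groups.

\smallskip\noindent
\emph{Case 1: $V$ is abelian.}
Then $V$ is a simple $\mathbb F_\ell S_N$-module for some prime $\ell$, corresponding to some shape $\mu$. Let $g$ be the image of $e_\tau$. It generates $V$, so $g\ne1$. A permutation of $[N]$ that exchanges two columns of equal length, keeping each entry in its row, fixes $e_\tau$. Take the columns as blocks and group them into families by length. It remains to show that the columns have length at most $d^2$.

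Since $e_\tau\notin S^{\mu\perp}$, the element $\kappa_\tau$ does not annihilate $V$. So it suffices to show that the antisymmetrizer of any set $I$ of more than $d^2$ coordinates does. Let $v\in V$ and $\bx\in D^N$. For a permutation $\sigma$ of $I$ put $v_\sigma=\sigma v\sigma^{-1}$. Some two coordinates in $I$ carry equal entries both in $\bx$ and in $v_\sigma\bx$. Let $\rho$ be the transposition of the lexicographically first such pair. Then $v_{\rho\sigma}\bx=\rho v_\sigma\bx=v_\sigma\bx$.

Thus $\sigma\mapsto\rho\sigma$ is a sign-reversing involution that preserves the coset of $v_\sigma$ modulo the stabilizer of $\bx$ in $V$. As $V$ is abelian, $\prod_\sigma v_\sigma^{\mathrm{sgn}\,\sigma}$ fixes $\bx$. This holds for every $\bx$, as required.

\smallskip\noindent
\emph{Case 2: $V$ is a product of nonabelian simple groups.}
Let $S$ be a factor and $\bx$ a point it moves. Since $S$ is generated by commutators, there are $s,s'\in S$ with $ss'\bx\ne s's\bx$.

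At most one other factor has both $s\bx$ and $s'\bx$ in its orbit of $\bx$. Indeed, suppose that $a,b$ lie in two different other factors, with $a\bx=s\bx$ and $b\bx=s'\bx$. Then $s's\bx=ab\bx=ba\bx=ss'\bx$, a contradiction.

Partition $[N]$ into at most $d^3$ parts according to the entries of $\bx$, $s\bx$ and $s'\bx$. Split the parts of size less than $5$ into singletons, and let $A$ be the product of the alternating groups of the parts. The group $A$ fixes these three points, so it permutes a set of at most two factors that contains $S$. Being perfect, $A$ normalizes $S$. By Schreier's conjecture it acts on $S$ by inner automorphisms.

We take blocks of size one. If $A$ centralizes $S$, use the parts as families and any $g\in S\setminus\{1\}$. Otherwise some $3$-cycle $\sigma\in A$ acts on $S$ as conjugation by a unique $g\in S\setminus\{1\}$. By uniqueness, $g$ commutes with every element of $A$ that commutes with $\sigma$. Remove the three points of $\sigma$ from their part and make them singleton families.
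\end{proof}

\subsection{Automorphisms are determined by few points}

Fix an element $0\in D$. The \emph{weight} of a tuple is the number of its entries different from $0$.

\begin{theorem}\label{the:base}
If $\Gm$ is strongly rigid, there is $c$ such that, for every $N$, only the identity of $\Aut_N$ fixes all tuples of weight at most $c$.
\end{theorem}

\begin{proof}
Put $t=3(q-1)$ and $c=(4d^3+3)\,t\,d^{d^2+2}$. Suppose that the subgroup $M$ fixing these tuples is nontrivial. Take $g\in M$ from Lemma~\ref{lem:symmetric}, and a tuple $\bx$ of least weight moved by $g$. Its weight exceeds $c$. So some family has $t+1$ blocks on which $\bx$ takes the same value $\bw\in D^r$, different from $\bo=(0,\dots,0)$.

Choose $t$ of these blocks. The tuples that agree on them are the fixed points of their alternating group, so $g$ permutes these tuples. Identify them with $D^m\times D^r$, where $m=N-tr$. Write the induced permutation as
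\[
\bar g(\bz,\bv)=(e_\bv(\bz),\bv'),\qquad\text{where }e_\bv:D^m\to D^m .
\]
Let $\bx=(\bx_0,\bw)$. By minimality $e_\bo(\bx_0)=\bx_0$. On the other hand $e_\bw(\bx_0)\ne\bx_0$. Indeed, $g\bx$ takes a common value on all $t+1$ blocks, one of which is part of $\bx_0$, so equality would give $g\bx=\bx$.

Since $q-1$ divides $t$, for every $f\in\Gm$ the permutation $\bar g$ preserves
\begin{equation}\label{eq:gbar}
f\tp m(\bz_1,\dots,\bz_n)\cdot\big[f\tp r(\bv_1,\dots,\bv_n)\ne0\big].
\end{equation}
We now construct a nontrivial controlled symmetry.

\smallskip\noindent
\emph{Case 1: every $e_\bv$ is bijective.}
If $f\tp r(\bv_1,\dots,\bv_n)\ne0$, then by \eqref{eq:gbar} the bijection $(e_{\bv_1},\dots,e_{\bv_n})$ preserves all nonzero values of $f\tp m$. It therefore preserves $f\tp m$. Hence $\theta_h=e_{h(\bo)}^{-1}e_{h(\bw)}$, with $h$ applied entrywise, is a controlled symmetry. It is nontrivial because $e_\bw\ne e_\bo$.

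\smallskip\noindent
\emph{Case 2: $e_\bv(\bz)=e_\bv(\bz')$ for some $\bv$ and some $\bz\ne\bz'$.}
We pass to characteristic zero. Let $\chi:K\to\mathbb C$ be multiplicative and injective, with $\chi(0)=0$. Consider a gadget with arbitrary degrees, no constants and scalar $1$. Let $F$ be the complex function it defines when each $f$ is replaced by $\chi\circ f$. Let $C$ count the assignments to the hidden variables that make all constraints nonzero.

Let $\xi$ and $\nu$ assign values in $D^m$ and $D^r$ to the free variables. Summing \eqref{eq:gbar} over the hidden variables shows that $\bar g$ preserves both $F\tp m(\xi)C\tp r(\nu)$ and $C\tp m(\xi)C\tp r(\nu)$. Since $g$ preserves $C\tp N$, the permutation $\bar g$ also preserves $C\tp m(\xi)C\tp r(\nu)^t$. As $t>1$, comparing the last two expressions shows that $C\tp r(\nu)$ is preserved whenever they are nonzero. Therefore
\begin{equation}\label{eq:cancel}
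F\tp m(e_\nu\xi)=F\tp m(\xi)\quad\text{and}\quad C\tp m(e_\nu\xi)=C\tp m(\xi)\qquad\text{if }C\tp m(\xi)C\tp r(\nu)\ne0,
\end{equation}
where $e_\nu$ acts variable by variable.

Call a gadget with free variables $x,\by$ \emph{centered} if there is $\by_0$ with $C(b,\by_0)>0$ for all $b\in D$. We claim that every centered gadget satisfies
\begin{equation}\label{eq:rows}
F\tp m(\bz,\cdot)=F\tp m(\bz',\cdot).
\end{equation}
Let $\nu$ assign $\bv$ to $x$ and $r$ copies of $\by_0$ to $\by$. By \eqref{eq:cancel}, the rows at $\bz$ and $\bz'$, both of $F\tp m$ and of $C\tp m$, agree wherever both rows of $C\tp m$ are nonzero.

Apply this to two copies of the gadget that share $\by$, which becomes hidden. The counting function of the new gadget is the Gram matrix $\sum_\by C(x,\by)C(x',\by)$, and all its entries are positive. So the rows $C\tp m(\bz,\cdot)$ and $C\tp m(\bz',\cdot)$ have the same inner product with every row of $C\tp m$. They are therefore equal. Since $F$ vanishes where $C$ does, \eqref{eq:rows} follows.

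Now take a variable $(\bu,h)$ for every $\bu\in D^m$ and every $h:D\to D$. Let $x$ be the variable $(\bz,\id)$, and let $\by$ list the variables with constant $h$. Call a constraint $f((\bu_1,h_1),\dots,(\bu_n,h_n))$ \emph{allowed} if $f(h_1(b),\dots,h_n(b))\ne0$ for all $b$. Call an equality allowed if it joins two variables with the same nonconstant $h$. Any product of allowed constraints and equalities gives a gadget, once equal variables are identified. This gadget is centered, as the assignments $(\bu,h)\mapsto h(b)$ show.

Let $\iota(\bu,h)=\bu$, and consider the assignments $\sigma$ with values in $D^m$ that agree with $\iota$ on $\by$. Such a $\sigma$ agrees with $\iota$ on all allowed constraints $\chi\circ f\tp m$ and on all allowed equalities exactly when $\theta_h=\sigma(\cdot,h)$ is a controlled symmetry. By Lemma~\ref{lem:indicator} and \eqref{eq:rows}, there are as many controlled symmetries with $\theta_\id\bz=\bz'$ as with $\theta_\id\bz=\bz$. The identity is of the second kind, so a nontrivial one exists.
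\end{proof}

Applied to the language of all functions defined by gadgets over $\cH$, this proves Theorem~\ref{the:structure}(1).

\subsection{Nilpotence}

From here to the end of Section~\ref{sec:hardness}, $\Gm$ is strongly rigid.

\begin{lemma}\label{lem:super}
There is $n_0$ with the following property. Let $g\in\cC$, and let $\ba,\bb$ and $\bu_j,\bv_j$ for $j\in[n_0]$ be tuples over $D$. Suppose that
\[
g(\ba,\bz_1,\dots,\bz_{n_0})=g(\bb,\bz_1,\dots,\bz_{n_0})
\]
for all choices $\bz_j\in\{\bu_j,\bv_j\}$ in which some $\bz_j$ is $\bu_j$. Then equality also holds when $\bz_j=\bv_j$ for all $j$.
\end{lemma}

\begin{proof}
By Theorem~\ref{the:base}, $\log|\Aut_N|=O(N^{c+1})$. Put $n_0=c+2$ and suppose that the statement fails. Repeating or omitting entries of the tuples, we may assume that $g=\Phi_1$ for an automorphism $\Phi$. Let $\Psi=(\Phi\times\Phi)^{-1}\rho\,(\Phi\times\Phi)$, where $\rho$ exchanges the first coordinates of the two factors. Then $\Psi$ fixes $(\ba,\bz,\bb,\bz)$ exactly when $g(\ba,\bz)=g(\bb,\bz)$.

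For a large integer $L$, take one block of coordinates for $(\ba,\bb)$, and blocks $(j,1),\dots,(j,L)$ for $(\bz_j,\bz_j)$, for each $j\in[n_0]$. The total number of coordinates is $N=O(L)$. For $i\in[L]^{n_0}$ let $\bx_i$ have $(\ba,\bb)$ in the first block, $(\bv_j,\bv_j)$ in block $(j,i_j)$, and $(\bu_j,\bu_j)$ in the other blocks $(j,\cdot)$. Let $\Psi_i\in\Aut_N$ act as $\Psi$ on the first block and the blocks $(j,i_j)$.

Then $\Psi_i$ moves $\bx_i$ and fixes every other $\bx_{i'}$. Fixing these points one at a time gives a chain of subgroups with $L^{n_0}$ strict steps. So $\log_2|\Aut_N|\ge L^{c+2}$, which is impossible for large $L$.
\end{proof}

Lemma~\ref{lem:super} says that the algebra $(D,\cC)$ is \emph{supernilpotent}. Kearnes and Szendrei \cite{KS20} proved that every finite supernilpotent algebra is left nilpotent. This gives congruences
\[
D^2=\beta_0\supseteq\beta_1\supseteq\dots\supseteq\beta_s=\beta_{s+1},\qquad\text{with }\beta_s\text{ the equality relation},
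\]
such that for all $g\in\cC$, all tuples $\bu,\bv$, and all tuples $\ba,\bb$ that are entrywise $\beta_j$-related,
\begin{equation}\label{eq:central}
g(\ba,\bu)=g(\bb,\bu)\quad\Longrightarrow\quad\big(g(\ba,\bv),\,g(\bb,\bv)\big)\in\beta_{j+1}.
\end{equation}

\begin{lemma}\label{lem:collapse}
Let $g(x,\bw)\in\cC$ satisfy $g(g(x,\bw),\bw)=g(x,\bw)$. If $g(\cdot,\bw)$ is not injective for some $\bw$, then $g(a,b,\dots,b)=b$ for some $a\ne b$.
\end{lemma}

\begin{proof}
Choose $a\ne a'$ and $\bw$ with $g(a,\bw)=g(a',\bw)$ and $(a,a')\in\beta_j$, with $j$ as large as possible. Let $B$ be the $\beta_{j+1}$-class of $a'$, so that $a\notin B$. Put $\varepsilon(x,y)=g(x,y,\dots,y)$.

For $x,y\in B$ the element $\varepsilon(x,y)$ lies in $B$, and it has the same image as $x$ under $\varepsilon(\cdot,y)$. By the choice of $j$ we get $\varepsilon(x,y)=x$. In particular $\varepsilon(a',\cdot)$ is constant on $B$, with value $a'$.

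By \eqref{eq:central} applied to $a,a'$, the mapping $\varepsilon(a,\cdot)$ sends $B$ into $B$. By \eqref{eq:central} applied to $\beta_l$-related $y,y'\in B$, it sends them to $\beta_{l+1}$-related elements. So some power of this mapping is constant on $B$, and its value $b$ satisfies $\varepsilon(a,b)=b$.
\end{proof}

We next use a version of the twin monoid from \cite{KS20}. A \emph{twin family on $D^k$} is a family of mappings $\phi_\bw:D^k\to D^k$, indexed by $\bw\in D^r$ for some $r\ge1$, with two properties. Each coordinate of $\phi_\bw(\bx)$ is an operation of $\cC$ in $(\bx,\bw)$, and $\phi_\bw$ is the identity whenever $\bw$ is constant. The family has \emph{depth $j$} if $\bw$ is divided into $j$ parts and $\phi_\bw$ is the identity as soon as one part is constant.

Every $\phi_\bw$ is a permutation. Indeed, if $\phi_\bw(\ba)=\phi_\bw(\bb)$ and $\ba,\bb$ are $\beta_j$-related, then replacing $\bw$ by a constant tuple in \eqref{eq:central} shows that they are $\beta_{j+1}$-related. Products of twin families are twin families, and so are inverses, which are powers. Hence the permutations $\phi_\bw$ from all twin families on $D^k$ form a group $T_k$.

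A family of depth $n_0+1$ consists of identities. To see this, apply Lemma~\ref{lem:super} with $\ba=(\bx,\bo)$ and $\bb=(\bx,\bw_0)$, where $\bw_0$ is the first part, and with constant tuples $\bu_j$. An iterated commutator of $n_0+1$ families with separate parameters has depth $n_0+1$. So $T_k$ is nilpotent.

\begin{lemma}\label{lem:coprime}
The order of $T_1$ is prime to $p$.
\end{lemma}

\begin{proof}
Let $P_k$ be the Sylow $p$-subgroup of $T_k$, and suppose that $P_1\ne1$.

\smallskip\noindent
\emph{Step 1.}
A \emph{slice} of $\gamma\in T_k$ is a mapping $x_i\mapsto\gamma(\bx)[i]$ with the other coordinates of $\bx$ fixed. Treating those coordinates as additional parameters shows that slices belong to $T_1$. We claim that slices of elements of $P_k$ belong to $P_1$.

For a twin family $\phi$, the mappings $\sigma_\bw(\bx)=(\phi_\bw(\bx)[1],x_2,\dots,x_k)$ form a twin family, and $\phi_\bw\sigma_\bw^{-1}$ does not change the first coordinate. Continuing in this way, we see that $T_k$ is generated by elements that change only one coordinate. As $T_k$ is nilpotent, $P_k$ is generated by their $p$-parts, whose slices lie in $P_1$. Therefore $P_k$ preserves every product of $P_1$-orbits.

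A slice of an element of $P_k$ thus preserves every $P_1$-orbit. Its part of order prime to $p$ does so too, and centralizes $P_1$. The centralizer of a transitive $p$-group acts without fixed points on a set of $p$-power size, so it is a $p$-group. Hence that part is trivial.

\smallskip\noindent
\emph{Step 2.}
Call a twin family on $D$ a \emph{$p$-family} if all its members lie in $P_1$. A suitable power of a twin family is a nontrivial $p$-family. Choose a nontrivial $p$-family $\zeta$ of the largest possible depth $j\le n_0$. Let $Z$ be the finite set of all $p$-families of depth $j$ with the same parts as $\zeta$.

Let $z\in Z$ and $\Phi\in\Aut_k$. We claim that there are $z^1,\dots,z^k\in Z$ with
\begin{equation}\label{eq:conjugate}
\Phi^{-1}\circ(z_\bw\times\id\times\dots\times\id)\circ\Phi=z^1_\bw\times\dots\times z^k_\bw\qquad\text{for all }\bw.
\end{equation}
The left side is a twin family of depth $j$ with members in $P_k$. Let $\sigma_{\bu,\bw}\in P_1$ be its slice in coordinate $i$ when the other coordinates are $\bu$. Then $\sigma_{\bu,\bw}\sigma_{\bu',\bw}^{-1}$ is a $p$-family of depth $j+1$, with the new part $(\bu,\bu')$. It is trivial by the choice of $j$. So the slice does not depend on $\bu$, which proves \eqref{eq:conjugate}.

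\smallskip\noindent
\emph{Step 3.}
Fix $\bw$ with $\zeta_\bw\ne\id$. We show that $\theta_h=\zeta_{h(\bw)}$ satisfies (C2), contrary to strong rigidity. Let $f,h_1,\dots,h_n$ be as in (C2), and let $\Omega$ be the support of $f$. For $z\in Z$ and $\bs\in\Omega$ put
\[
z\bs=\big(z_{h_1(\bw)}(\bs[1]),\dots,z_{h_n(\bw)}(\bs[n])\big).
\]
This is an operation of $\cC$ applied to $\bs$ and to some of the tuples $(h_1(b),\dots,h_n(b))\in\Omega$. So $z\bs\in\Omega$. Define $\psi:\Omega\to(K^*)^Z$ by $\psi(\bs)(z)=f(z\bs)/f(\bs)$.

Since $\Phi$ preserves $f\tp k$, equation \eqref{eq:conjugate} gives
\[
\psi(\Phi_1(\bs_1,\dots,\bs_k))(z)=\prod_i\psi(\bs_i)(z^i).
\]
Consequently, for every $g\in\cC$ there are endomorphisms $L_i$ of the group $(K^*)^Z$ with $\psi(g(\bs_1,\dots,\bs_k))=\prod_iL_i\psi(\bs_i)$.

Apply this to the operation defining $\zeta$, once with the parameters above and once with all parameters equal to one tuple from $\Omega$. The results are $\psi(\zeta\bs)$ and $\psi(\bs)$. So their quotient is independent of $\bs$. The order $p^e$ of $\zeta$ is prime to $|K^*|$, and hence this quotient is $1$.

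It follows that $f(\zeta\bs)/f(\bs)$ is constant along each orbit of $\zeta$. Its $p^e$-th power is then $1$, so it is $1$. The permutation $(\theta_{h_1},\dots,\theta_{h_n})$ thus preserves the nonzero values of $f$, and therefore preserves $f$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Modular Primitive Positive Definitions}\label{sec:pp}

\subsection{Counting automorphisms with regular gadgets}

\begin{lemma}\label{lem:separating}
There is $\eta(x,\by)\in\Gm$ whose rows at $x$ are nonzero and pairwise nonproportional.
\end{lemma}

\begin{proof}
Let $a\ne a'$. Let $\theta_h$ exchange the points $(a,a')$ and $(a',a)$ of $D^2$ when $h$ is bijective, and be the identity otherwise. By strong rigidity (C2) fails for some $f,h_1,\dots,h_n$. At a variable with bijective $h_i$ all rows of $f$ are nonzero. If its rows at $a$ and $a'$ are proportional, the exchange at this variable preserves $f\tp2$. So at one such variable they are not proportional.

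Multiply the functions obtained for all pairs $a\ne a'$, letting them share only this variable. Add further copies to make its degree regular.
\end{proof}

\begin{lemma}\label{lem:lovasz}
Let $X=D^k$, $\bar x\in X^n$ and $\Lambda\subseteq X^n$. Suppose that the number of $\Phi\in\Aut_k$ with $\Phi\bar x\in\Lambda$ is prime to $p$. Then $\sum_{\bar z\in\Lambda}F\tp k(\bar z)\ne0$ for some $F\in\Gm$.
\end{lemma}

\begin{proof}
The rows of $\eta\tp k$ are nonzero and pairwise nonproportional. Take $|X|+n$ constraints $\eta$ on disjoint tuples of distinct variables, and let $V$ be the set of these variables. We evaluate a constraint $f$ on an assignment $\sigma:V\to X$ by using $f\tp k$. Let $\Pi(\sigma)$ be the product of the chosen constraints. There is a surjective $\iota:V\to X$ with $\Pi(\iota)\ne0$ that maps a tuple $\bar v$ of distinct variables to $\bar x$.

Call a product of constraints on $V$ \emph{neutral} if all degrees in it are divisible by $q-1$. Let $\Sigma$ be the set of assignments that agree with $\iota$ on all neutral products. We will show that
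\begin{equation}\label{eq:sigma}
\Sigma=\{\Phi\circ\iota\mid\Phi\in\Aut_k\}.
\end{equation}
Then the sum of $\Pi(\sigma)[\sigma\in\Sigma]$ over all $\sigma$ with $\sigma(\bar v)\in\Lambda$ is nonzero. By Lemma~\ref{lem:indicator} it stays nonzero when the indicator is replaced by some neutral product. That product together with $\Pi$ is a regular gadget with free variables $\bar v$, and it defines the required $F$.

One inclusion in \eqref{eq:sigma} is clear. Let $\sigma\in\Sigma$. The $(q-1)$-st power of a constraint is neutral, so the same constraints vanish at $\sigma$ and $\iota$. Consider products of the remaining constraints. The ratio of the values of such a product at $\sigma$ and $\iota$ depends only on its vector of degrees modulo $q-1$. This defines a homomorphism from a subgroup of $\mathbb Z_{q-1}^V$ to $K^*\cong\mathbb Z_{q-1}$, and it extends to the whole group. So there are $\lambda_v\in K^*$ with
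\[
f\tp k(\sigma v_1,\dots,\sigma v_l)=f\tp k(\iota v_1,\dots,\iota v_l)\,\lambda_{v_1}\cdots\lambda_{v_l}
\]
for all $f\in\Gm$ and all $v_1,\dots,v_l\in V$.

Taking $f=\eta$ shows that $\sigma v=\sigma v'$ implies $\iota v=\iota v'$ and $\lambda_v=\lambda_{v'}$. As $\iota$ is surjective, $\sigma=\Phi\circ\iota$ for a permutation $\Phi$ of $X$, and $\lambda_v=\lambda(\iota v)$ for a function $\lambda$ on $X$.

Let $\delta$ be regular and $H(z,\by_1,\dots,\by_\delta)=\prod_j\eta(z,\by_j)$. Both $H$ and $\sum_zH$ belong to $\Gm$. Comparing the displayed identity for these two functions gives
\[
\sum_{z\in X}(\lambda(z)-1)\prod_{j=1}^\delta\eta\tp k(z,\bar y_j)=0\qquad\text{for all }\bar y_1,\dots,\bar y_\delta .
\]
Any two points of $X$ are separated by a product of $q-1$ columns of $\eta\tp k$. If their rows have different supports, use a power of one column; otherwise use a ratio of two columns. By Lemma~\ref{lem:indicator}, followed by multiplication by one more column, the products of a regular number of columns span $K^X$. Hence $\lambda=1$.

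Finally, for $a\in D$ the permutation $\Phi$ preserves both $\eta\tp k$ and $\eta(a,\cdot)\tp k$. So the rows of $\eta\tp k$ at $(a,\dots,a)$ and at its image are equal, and $\Phi$ fixes this tuple. Thus $\Phi\in\Aut_k$.
\end{proof}

\subsection{Avoiding cancellation}

The order of $\Aut_k$ may be divisible by $p$, and so may the order of the relevant stabilizer. We therefore add free variables until the stabilizer has order prime to $p$. We choose them so that they can afterwards be replaced by constants.

\begin{theorem}\label{the:weights}
Let $A_1,\dots,A_k$ be the classes of a congruence of a nonempty invariant relation $R\subseteq D^n$. There is $P\in\Gm$ such that $\sum_{\br\in A_i}P(\br)\ne0$ for every $i$.
\end{theorem}

\begin{proof}
Choose $\br_i\in A_i$, and put $\bar\br=(\br_1,\dots,\br_k)$ and $X=D^k$. Call $Y\subseteq X$ \emph{collapsible} if there are $k$-ary operations $\gamma_1,\dots,\gamma_k\in\cC$ with
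\[
\gamma_i(\bar\br)\in A_i\quad\text{for all }i,\qquad\gamma_1|_Y=\dots=\gamma_k|_Y .
\]
The empty set is collapsible. Fix a maximal collapsible $Y$ and such operations. By idempotence $Y$ contains the constant tuples. Define
\[
\cC_i=\{g\in\cC\text{ of arity }k\mid g(\bar\br)\in A_i,\ g|_Y=\pi_i|_Y\},\qquad\cA=\cC_1\times\dots\times\cC_k .
\]
Viewed as mappings $X\to X$, the members of $\cA$ form a monoid.

\smallskip\noindent
\emph{Claim 1. Every $g\in\cC_i$ is a permutation in its $i$-th variable, for all values of the others.}

Suppose that this fails, say for $i=1$. Replace $\sigma=(g,\pi_2,\dots,\pi_k)\in\cA$ by an idempotent power. By Lemma~\ref{lem:collapse}, $\sigma$ maps some $\bz=(a,b,\dots,b)$ with $a\ne b$ to a constant tuple. Since $\sigma$ fixes $Y$ pointwise, $\bz\notin Y$. The operations $\gamma_i\circ\sigma$ show that $Y\cup\{\bz\}$ is collapsible, a contradiction.

\smallskip\noindent
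\emph{Claim 2. $\cA$ is a group.}

Let $(g_1,\dots,g_k)\in\cA$. By Claim~1 the mapping $\sigma=(g_1,\pi_2,\dots,\pi_k)$ is a permutation, and its inverse is a power of it. Composing with $\sigma^{-1}$ makes the first component $\pi_1$. Treating the other components in turn gives the identity.

\smallskip\noindent
\emph{Claim 3. $|\cC_i|$ is prime to $p$.}

Let $\phi$ be a twin family on $D$, and let $\bw$ be a tuple of $k$-ary operations from $\cC$. The mapping $g\mapsto\phi_\bw(g)$ permutes the $k$-ary operations of $\cC$, and at each point of $X$ it acts by an element of $T_1$. By Lemma~\ref{lem:coprime} these mappings generate a group $G$ of order prime to $p$.

Call two operations equivalent if they agree on $Y$ and map $\bar\br$ to the same class. The group $G$ preserves this equivalence, and $\cC_i$ is one of its classes. It suffices to show that $\cC_i$ lies in the orbit of $\pi_i$, because that orbit is then a disjoint union of images of $\cC_i$.

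Let $i=1$ and $g\in\cC_1$. By Claim~1 some iterate $g'$ of $g$ in the first variable is the inverse of $g$ in that variable. Then
\[
\phi_{\bw,y}(x)=g\big(g'(x,y,\dots,y),\bw\big)
\]
is a twin family. With the parameters $\bw=(\pi_2,\dots,\pi_k)$ and $y=\pi_1$ it maps $\pi_1$ to $g$.

\smallskip
By Claims~2 and~3 the subgroup $\Aut_k\cap\cA$ has order prime to $p$. It consists of the automorphisms that fix $Y$ pointwise and map $\bar\br$ into $A_1\times\dots\times A_k$. Apply Lemma~\ref{lem:lovasz} to the $n$ points of $X$ formed by $\bar\br$, followed by the points of $Y$, with $\Lambda$ expressing these two conditions. We obtain $F\in\Gm$ on $D^n\times D^Y$ such that
\[
\overline F(A_i,\pi_i|_Y)\ne0\quad\text{for all }i,\qquad\text{where }\overline F(A,\by)=\sum_{\br\in A}F(\br,\by).
\]

Any $\Phi\in\Aut_N$ maps a product $B_1\times\dots\times B_N$ of classes bijectively onto a product $B'_1\times\dots\times B'_N$ of classes, since $\Phi$ and $\Phi^{-1}$ have their components in $\cC$. Hence
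\[
\prod_l\overline F(B_l,\by_l)=\prod_l\overline F\big(B'_l,\Phi_l(\by_1,\dots,\by_N)\big).
\]
So the support of $\overline F$ is preserved by $\cC$. Applying $\gamma_i$ to the $k$ points above gives $\overline F(A_i,\gamma_i|_Y)\ne0$. The tuple $\by=\gamma_i|_Y$ does not depend on $i$, and $P=F(\cdot,\by)$ is the required function.
\end{proof}

Theorem~\ref{the:weights}, applied to the equality relation on $D$, gives a nowhere zero unary function $u\in\Gm$. It lets us correct degrees. Let
\[
\Gm^\circ=\{g\mid g(x_1,\dots,x_n)u(x_1)\cdots u(x_n)\in\Gm\}.
\]
Each member of $\Gm^\circ$ has the form $f\cdot\prod_iu(x_i)^{q-2}$ with $f\in\Gm$, a product in which every variable has degree $q-1$. Hence $\Gm^\circ$ is closed under products, adding and identifying variables, substituting constants, and summing out a variable with the weight $u$. Also, $\Gm^\circ$ and $\Gm$ have the same supports, and $\Gm^\circ$ contains the indicator $f^{q-1}$ of each of them. We call these supports \emph{definable} relations.

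\begin{proposition}\label{pro:pp}
Definable relations are closed under conjunction, substitution of constants and existential quantification.
\end{proposition}

\begin{proof}
Only the last assertion needs proof. A nonempty definable relation $R(\bx,\bz)$ is invariant, and agreement on $\bx$ is a congruence of it. Take $P$ from Theorem~\ref{the:weights}. The function $\sum_\bz P(\bx,\bz)R(\bx,\bz)$ belongs to $\Gm$, and its support is $\exists\bz\,R$.
\end{proof}

Applied to the functions defined by gadgets over $\cH$ and equality, this proves Theorem~\ref{the:structure}(2).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hardness and an Algorithm}\label{sec:hardness}

We regard a function $M(\bx,\by)$ as a matrix. A \emph{row class} is the set of all $\bx$ with a given nonzero row, and column classes are defined in the same way. The \emph{reduced matrix} $\overline M$ has one row for each row class and one column for each column class.

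\begin{lemma}\label{lem:invertible}
Let $M\in\Gm^\circ$ be nonzero, with $\overline M$ square and invertible. Then every row class is definable. Moreover, some $P\in\Gm$ vanishes outside the row classes and has sum $1$ on each of them. The same holds for columns.
\end{lemma}

\begin{proof}
Each $\Phi\in\Aut_k$ preserves $M\tp k$ and permutes its columns. So it maps nonzero rows to nonzero rows, and proportional rows to proportional rows. Hence the tuples with nonzero rows form an invariant relation, and proportionality is a congruence of it. As $\overline M$ is invertible, its classes are the row classes. The same applies to columns.

Theorem~\ref{the:weights} gives $P_0,Q_0\in\Gm$ whose sums over the row and column classes form invertible diagonal matrices $A$ and $B$. Choose $N\ge1$ with $(\overline MB\overline M^{\mathsf T}A)^N=I$. Consider a path $\bx,\by_1,\bx_1,\dots,\by_N,\bx'$ with $M$ on its edges and $P_0,Q_0$ on its inner vertices. Summing out the inner vertices gives a function $J(\bx,\bx')\in\Gm^\circ$. It vanishes outside the row classes, and on them it is given by the diagonal matrix
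\[
(\overline MB\overline M^{\mathsf T}A)^NA^{-1}=A^{-1}.
\]
Substituting constants for $\bx'$ defines each row class, and we can take $P(\bx)=P_0(\bx)J(\bx,\bx)$.
\end{proof}

A relation $R(\bx,\by)$ is \emph{rectangular} if $(\ba,\mathbf c),(\bb,\mathbf c),(\bb,\mathbf d)\in R$ implies $(\ba,\mathbf d)\in R$. From any failure of this property we extract a standard hardness gadget in the sense of \cite{KB25}, with weights that protect it from cancellation.

\begin{proposition}\label{pro:hard}
If some definable relation $R(\bx,\by)$ is not rectangular, then $\Gm$ has a regular simulation of independent sets.
\end{proposition}

\begin{proof}
Write $N(\by)=\{\bx\mid R(\bx,\by)\}$, and consider the nonempty intersections of one or more such sets. Since $R$ is not rectangular, one of them is properly contained in another. Choose such a pair $A\subsetneq A'$ with $|A'\setminus A|$ least, and put $B=\{\by\mid N(\by)\supseteq A\}$.

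For $\by\in B$ the set $N(\by)\cap A'$ is either $A$ or $A'$, and both cases occur. The sets $A'$ and $B$ are definable using constants. Hence the indicator $M$ of $R\cap(A'\times B)$ belongs to $\Gm^\circ$, and
\[
\overline M=\begin{pmatrix}1&1\\1&0\end{pmatrix}.
\]
Take $E=M$, and take $P,Q$ from Lemma~\ref{lem:invertible}. The resulting instances are regular. Grouping their assignments by classes shows that they count independent sets.
\end{proof}

The algorithm in the remaining case follows Cai and Chen \cite{CC17}. It uses the compact representations of \cite{BD06,DR13}, which an NP oracle finds directly.

\begin{proposition}\label{pro:algorithm}
If every definable relation is rectangular, for every division of its variables into two parts, then $\Gm$ is summable.
\end{proposition}

\begin{proof}
\emph{A Mal'tsev operation.}
This step is the classical argument; see \cite{HM73,DR13}. Consider the idempotent ternary operations that preserve all definable relations. Their tables form a relation with variables indexed by $D^3$. It is a finite conjunction of definable relations, with constants at the constant triples. Project it to the two sets of variables $(a,b,b)$ and $(b,b,a)$, where $a\ne b$.

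By Proposition~\ref{pro:pp} the result is definable, hence rectangular. Applying rectangularity to the three projections gives an operation $\varphi$ that preserves all definable relations and satisfies $\varphi(a,b,b)=\varphi(b,b,a)=a$.

\smallskip\noindent
\emph{Proportional rows.}
Let $f(\by,z)\in\Gm$, where $z$ is a single variable, and let $f(\by_0,\cdot)\ne0$. We claim that the set of all $\by$ with $f(\by,\cdot)$ proportional to $f(\by_0,\cdot)$ is definable.

Dividing by the factors $u$, we may replace $f$ with a function $g\in\Gm^\circ$. Let $B$ be the support of $g(\by_0,\cdot)$, let $b_0\in B$, and let $A$ be the support of $g(\cdot,b_0)$. By rectangularity every row indexed by $A$ has support $B$. Define
\[
M(\by,b)=\frac{g(\by,b)\,g(\by_0,b_0)}{g(\by,b_0)\,g(\by_0,b)}\quad\text{on }A\times B,\qquad M=0\text{ elsewhere}.
\]
Writing inverses as $(2q-3)$-rd powers shows that $M\in\Gm^\circ$. We have to define the set of $\by$ whose row in $M$ equals $1$ on $B$.

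Let $G\le(K^*)^B$ be the group generated by the nonzero rows. The evaluations at the elements of $B$ separate the elements of $G$, so they generate its character group $\mathrm{Hom}(G,K^*)$. The row of $\by_0$ and the evaluation at $b_0$ are trivial. So for large $l$ the function $\prod_{i,j\in[l]}M(\by_i,b_j)$ has the character table of $G$ as its reduced matrix. This table is invertible, because the exponent of $G$ divides $q-1$. By Lemma~\ref{lem:invertible} the row class of $(\by_0,\dots,\by_0)$ is definable. Substituting $\by_0$ for $\by_2,\dots,\by_l$ proves the claim.

\smallskip\noindent
\emph{Frames.}
Let $R$ be a relation preserved by $\varphi$. A \emph{frame} of $R$ stores, for each triple $(i,a,b)$, two tuples of $R$ that agree before position $i$ and have $a$ and $b$ at position $i$, if there are such tuples. For a relation of arity $0$ we store its truth value.

A frame allows us to test whether $\by\in R$ in polynomial time. Start with any stored tuple $\br$, and reject if there is none. Suppose that $\br$ agrees with $\by$ before position $i$. Look up the pair $(\bs,\bs')$ for $(i,\br[i],\by[i])$. If there is none, reject. Otherwise replace $\br$ by $\varphi(\br,\bs,\bs')\in R$, which also agrees with $\by$ at position $i$.

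\smallskip\noindent
\emph{The algorithm.}
Given an $n$-ary $f\in\Gm$, let $f_j(x_1,\dots,x_j)$ be its sum over the remaining variables. Choose a representative $v$ in each proportionality class of nonzero vectors of $K^D$, and an element $b_v$ with $v(b_v)\ne0$. Let $R_{j,v}$ be the set of all $\by\in D^{j-1}$ with $f_j(\by,\cdot)$ proportional to $v$. By the claim, $\varphi$ preserves $R_{j,v}$. We have
\[
f_{j-1}(\by)=f_j(\by,b_v)\cdot\frac{\sum_bv(b)}{v(b_v)}\qquad\text{for }\by\in R_{j,v},
\]
and $f_{j-1}(\by)=0$ if $\by$ lies in none of these relations.

Suppose that we have frames of all $R_{j',v}$ with $j'>j$. This formula evaluates $f_j$ in polynomial time, with at most one call to $f$. So we can test membership in $R_{j,v}$, and find a frame of it with polynomially many NP queries relative to $f$. We do this for $j=n,\dots,1$ and output $f_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
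\section{The Dichotomy}

\begin{proof}[Proof of Theorem~\ref{the:closed}]
We use induction on the largest size $d$ of a sort and, for fixed $d$, on the number of sorts of that size. If no sort has more than one element, a sum has a single term.

Otherwise let $D$ be a sort of size $d\ge2$. Let $\Gm_1$ consist of the functions with no variable of sort $D$, and $\Gm_2$ of those with all variables of sort $D$. These are closed languages, over the other sorts and over $D$ respectively. Neither has a regular simulation. By induction $\Gm_1$ is summable.

Given $f\in\Gm$, sum out its variables of sorts other than $D$. The result belongs to $\Gm_2$ and has the same sum as $f$. Each of its values is the sum of a function from $\Gm_1$, so it is PH-computable from $f$. It remains to show that $\Gm_2$ is summable.

If $\Gm_2$ is strongly rigid, then its definable relations are rectangular by Proposition~\ref{pro:hard}, and Proposition~\ref{pro:algorithm} applies. Otherwise consider $\Gm_2'$ and $\Gm_2''$. Their sorts have size less than $d$, so they are summable by Lemma~\ref{lem:derived} and induction. Now Proposition~\ref{pro:reduction} applies.
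\end{proof}

\begin{proof}[Proof of Theorems~\ref{the:main} and~\ref{the:weighted}]
By Lemma~\ref{lem:constants} we may consider instances with constants over $\Gm^{*p}$. If the domain of $\Gm^{*p}$ is empty, the problem is trivial. If $\Gm^{*p}$ simulates independent sets, the problem is $\#_p$P-hard by \cite{Fab08}.

Otherwise consider the closed language of all functions defined by gadgets over $\Gm^{*p}$. It does not simulate independent sets either, since a gadget over it unfolds to a gadget over $\Gm^{*p}$. By Theorem~\ref{the:closed} it is summable. The product of the constraints of an instance belongs to this language and can be evaluated in polynomial time. Hence the value of the instance is computable in $\mathrm{FP}^{\Sigma_j^{\mathrm P}}$ for a fixed $j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS17} S.~Aaronson, D.~Grier and L.~Schaeffer. The classification of reversible bit operations. In \emph{ITCS}, 2017. arXiv:1504.05155.

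\bibitem{Bul13} A.~A. Bulatov. The complexity of the counting constraint satisfaction problem. \emph{J. ACM}, 60(5), 2013.

\bibitem{BD06} A.~A. Bulatov and V.~Dalmau. A simple algorithm for Mal'tsev constraints. \emph{SIAM J. Comput.}, 36(1):16--27, 2006.

\bibitem{BK22} A.~A. Bulatov and A.~Kazeminia. Complexity classification of counting graph homomorphisms modulo a prime number. In \emph{STOC}, pages 1024--1037, 2022.

\bibitem{BK25} A.~A. Bulatov and A.~Kazeminia. Modular counting over 3-element and conservative domains. arXiv:2510.09950, 2025.

\bibitem{CC17} J.-Y. Cai and X.~Chen. Complexity of counting CSP with complex weights. \emph{J. ACM}, 64(3), 2017.

\bibitem{CCL13} J.-Y. Cai, X.~Chen and P.~Lu. Graph homomorphisms with complex values: a dichotomy theorem. \emph{SIAM J. Comput.}, 42(3):924--1029, 2013.

\bibitem{DM96} J.~D. Dixon and B.~Mortimer. \emph{Permutation Groups}. Springer, 1996.

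\bibitem{DR13} M.~Dyer and D.~Richerby. An effective dichotomy for the counting constraint satisfaction problem. \emph{SIAM J. Comput.}, 42(3):1245--1274, 2013.

\bibitem{Fab08} J.~Faben. The complexity of counting solutions to generalised satisfiability problems modulo $k$. arXiv:0809.1836, 2008.

\bibitem{FJ15} J.~Faben and M.~Jerrum. The complexity of parity graph homomorphism: an initial investigation. \emph{Theory of Computing}, 11:35--57, 2015.

\bibitem{GHLX11} H.~Guo, S.~Huang, P.~Lu and M.~Xia. The complexity of weighted Boolean \#CSP modulo $k$. In \emph{STACS}, 2011.

\bibitem{HM73} J.~Hagemann and A.~Mitschke. On $n$-permutable congruences. \emph{Algebra Universalis}, 3:8--12, 1973.

\bibitem{Jam78} G.~D. James. \emph{The Representation Theory of the Symmetric Groups}. Lecture Notes in Mathematics 682, Springer, 1978.

\bibitem{Jer18} E.~Je\v r\'abek. Galois connection for multiple-output operations. \emph{Algebra Universalis}, 79, 2018. arXiv:1612.04353.

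\bibitem{KB25} A.~Kazeminia and A.~A. Bulatov. Modular counting CSP: reductions and algorithms. arXiv:2501.04224, 2025.

\bibitem{KS20} K.~A. Kearnes and \'A.~Szendrei. Is supernilpotence super nilpotence? \emph{Algebra Universalis}, 81, 2020. arXiv:1907.03216.

\bibitem{Lov67} L.~Lov\'asz. Operations with structures. \emph{Acta Math. Acad. Sci. Hungar.}, 18:321--328, 1967.

\bibitem{MWX25} B.~Meng, J.~Wang and M.~Xia. The $\mathrm{FP}^{\mathrm{NP}}$ versus \#P dichotomy for \#EO. In \emph{STOC}, 2025.

\bibitem{TO92} S.~Toda and M.~Ogiwara. Counting classes are at least as hard as the polynomial-time hierarchy. \emph{SIAM J. Comput.}, 21(2):316--328, 1992.

\end{thebibliography}

\end{document}
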